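\documentclass[11pt]{amsart}
\usepackage{parskip}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand\R{\mathbb{R}}
\newcommand\BC{\mathbf{C}}
\newcommand\CA{\mathcal{A}}
\newcommand\CD{\mathcal{D}}
\newcommand\CE{\mathcal{E}}
\newcommand\CK{\mathcal{K}}
\newcommand\CM{\mathcal{M}}
\newcommand\CT{\mathcal{T}}
\newcommand\CV{\mathcal{V}}
\newcommand\eps{\varepsilon}
\newcommand\w{\omega}
\newcommand\del{\partial}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\newcommand\id{\mathrm{id}}
\newcommand{\res}{\mathbin{\vrule height 1.3ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.0ex}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
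\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stationary Integral Varifolds near Rigid Classical Cones]{The Structure of Stationary Integral Varifolds near Rigid Classical Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $\eps$-regularity theorem for arbitrary stationary integral varifolds, of any dimension and codimension, near a cone formed by $Q\geq 3$ distinct multiplicity one half-planes with a common boundary. The cone is only required to be \emph{rigid}: its cross-section cannot be split into a different stationary network with the same directions at infinity. A single point of density $\geq Q/2$ then forces the varifold to consist of $Q$ real-analytic sheets meeting along a real-analytic boundary. No stability, minimising, topological or ``no gaps'' hypothesis is made. In particular, a codimension one stationary integral varifold having as a tangent cone two distinct hyperplanes at an angle other than $60^\circ$ is locally the sum of two smooth minimal hypersurfaces. At $60^\circ$ this is false.

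The main point is that Scherk-type necks cannot die out along the spine. We show that, to leading order, they carry a divergence-free and uniformly elliptic stress, and deduce that their size defines a doubling measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The singular set of a stationary integral $n$-varifold can have dimension $n-1$, and according to the recent preprint \cite{openai} it is never larger. The model singularities of this dimension are the \emph{classical cones}, which are sums of half-planes with a common boundary. One would like to know when a varifold with such a tangent cone looks, near the point in question, like the cone. For general stationary integral varifolds this has been known, as far as we are aware, for a single cone: the triple junction, by the work of L.~Simon \cite{simon}. For other cones Simon's method is obstructed by \emph{density gaps}, that is, parts of the spine near which the varifold has no point of the density of the cone. Already for two transverse hyperplanes one must ask whether the sheets could cross along one part of the spine and be joined by small handles, as in Scherk's singly periodic surface, along another.

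We show that this does not happen. When the half-planes have multiplicity one, density gaps can coexist with a point of full density only if they are already possible for the one-dimensional cross-section.

Let $n\geq2$, $k\geq1$, $m:=n-1$, and write points of $\R^{n+k}=\R^{k+1}\times\R^m$ as $X=(x,y)$. Up to a rotation, a \emph{simple classical cone} is a varifold
$$\BC=\BC_0\times\R^m=\sum_{i=1}^Q|H_i|,\qquad H_i=\{(r\w_i,y):r\geq0,\ y\in\R^m\},$$
where $Q\geq3$ and $\w_1,\dotsc,\w_Q\in\R^{k+1}$ are distinct unit vectors with $\sum_i\w_i=0$. Its density along the spine $\{0\}\times\R^m$ is $Q/2$.

\begin{defn}
A \emph{splitting} of $\BC$ is a stationary integral $1$-varifold in $\R^{k+1}$ which is not a translate of $\BC_0$, and which outside a compact set consists of $Q$ multiplicity one rays with directions $\w_1,\dotsc,\w_Q$. We call $\BC$ \emph{rigid} if it has no splitting.
\end{defn}

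\begin{thmx}\label{thm:A}
Let $\BC$ be a rigid simple classical cone. There is $\eps=\eps(\BC)>0$ with the following property. If $V$ is a stationary integral $n$-varifold in $B_2\subset\R^{n+k}$ with
\begin{equation}\label{E:close}
\|V\|(B_2)\leq\big(1+\tfrac1{2Q}\big)\|\BC\|(B_2),\qquad d_{\mathcal H}\big(\spt\|V\|,\spt\|\BC\|\cap B_2\big)<\eps,
\end{equation}
then one of the following holds:
\begin{enumerate}
\item[(i)] $\Theta_V<Q/2$ everywhere in $B_1$;
\item[(ii)] $V\res B_1=\sum_{i=1}^Q|M_i|\res B_1$, where the $M_i$ are real-analytic minimal submanifolds-with-boundary, pairwise disjoint apart from a common real-analytic boundary, and $M_i$ tends to $H_i$ in $C^2$ as $\eps\to0$.
\end{enumerate}
\end{thmx}

We call $X$ a \emph{classical singularity} of $V$ if, near $X$, $V$ is a sum of at least three $C^{1,\alpha}$ submanifolds-with-boundary, not all tangent to one plane, which meet only along a common boundary containing $X$. Theorem \ref{thm:A} implies that a point at which \emph{one} tangent cone is a rigid simple classical cone is a classical singularity. In particular the tangent cone there is unique. Rescalings of Scherk's surface show that alternative (i) does occur.

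Rigidity is an elementary property of the vectors $\w_i$. In codimension one and for density less than $3$ it leads to a complete answer.

\begin{thmx}\label{thm:B}
Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$, and suppose that some tangent cone at $X$ is a simple classical cone with $Q\in\{4,5\}$. Suppose either that no two of its half-hyperplanes make an angle of $120^\circ$, or that $X$ is not a limit of triple junction singularities of $V$. Then $X$ is a classical singularity. If $Q=4$, then near $X$ the varifold $V$ is the sum of two embedded real-analytic minimal hypersurfaces which cross transversely.

Conversely, in any codimension, every simple classical cone with $Q\geq4$ having two half-planes at $120^\circ$ is the tangent cone to some stationary integral varifold at a point which is not a classical singularity.
\end{thmx}

Proposition \ref{prop:rigid} gives corresponding criteria in higher codimension. It also shows that, for every even $Q$ and every codimension, the rigid cones have positive measure among all simple classical cones. For the singular set we obtain the following.

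\begin{thmx}\label{thm:C}
Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$ which is a cycle mod $2$ (for instance, a limit of smooth properly embedded minimal hypersurfaces). Then
$$\spt\|V\|\cap\{\Theta_V<3\}=\Omega\cup\mathcal B\cup\mathcal X\cup\mathcal S,$$
where:
\begin{enumerate}
\item[(i)] $\Omega$ consists of regular points;
\item[(ii)] $\mathcal B$ consists of the singular points at which some tangent cone is a multiplicity two hyperplane;
\item[(iii)] $\mathcal X$ is a real-analytic $(n-1)$-dimensional submanifold, near each point of which $V$ is the sum of two transverse embedded minimal hypersurfaces;
\item[(iv)] $\dim_{\mathcal H}\mathcal S\leq n-3$, and $\mathcal S=\emptyset$ if $n=2$.
\end{enumerate}
If $V$ is only assumed to have no triple junction singularities, the same holds in $\{\Theta_V<5/2\}$.
\end{thmx}

The cone over the Clifford torus shows that the bound in (iv) is sharp.

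\subsection{Contextual Overview of Density Gaps}

Simon \cite{simon} proved that, near an integrable cylindrical cone in a multiplicity one class, either the excess decays or there is a density gap. For cylinders over cones of higher dimension, gaps really do occur next to points of full density \cite{szekelyhidi}. For classical cones, later work has excluded them by means of an additional hypothesis on the varifold.

One such hypothesis is stability in codimension one, which gives access to the theories of Schoen--Simon \cite{ss} and Wickramasekera \cite{wic}. For stable varifolds without classical singularities of lower density, Minter--Wickramasekera \cite{mw} treat classical cones of integer density. Minter treats density $5/2$ in \cite{minter}, which was our starting point, and all half-integer densities in \cite{minterQ}. For stable immersions see \cite{mx,wz}. Another possible hypothesis is topological. Becker-Kahn \cite{bk} treats four half-planes for two-valued Lipschitz graphs, and Becker-Kahn--Minter--Wickramasekera \cite{bkmw} do so under a separation condition in the gaps. They raise the question of when such an $\eps$-regularity theorem holds in \cite[Remark D]{bkmw}. Theorem \ref{thm:B} removes stability from the description of transverse double points, and of multiplicity one $5$-way junctions, in \cite[Theorem B]{minter}.

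The work closest to ours in technique is Bi's classification \cite{bi} of embedded minimal surfaces in $\R^3$ with density two at infinity. Near a pair of planes he uses a Lipschitz stopping radius. He also studies the measure which the tilt in the direction of the axis leaves on the axis, shows that it is a constant multiple of length, and relates it to the area deficit. Proposition \ref{prop:stress} below is a counterpart of these identities, in all dimensions and relative to a curved comparison surface. The use of a limiting stress goes back to Lin's defect measures \cite{lin}, and the balancing of Scherk towers is familiar from the constructions of Kapouleas \cite{kapouleas}.

\subsection{The Present Work}

A blow-up normalised by the excess relative to a cone cannot prove Theorem \ref{thm:A}. Near a point of full density the necks could be smaller than every power of the excess, and such a blow-up does not see them. We normalise instead by the volume of the necks, after subtracting an exact solution of the nonlinear junction problem. The resulting estimates have errors which are only known to be $o(1)$. They nevertheless suffice, because the limiting problem has a uniform doubling property, and we show that this property passes back to the varifold.

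We stress what is not proved here. The half-planes must have multiplicity one, so we do not recover the results of \cite{minter,minterQ,mw} in which branch points are present. We also say nothing about the set $\mathcal B$, near which, at least in smooth Riemannian metrics, necks can accumulate \cite{dhls}.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Basic Notation}

We write $B_s(X)$ and $B^m_s(y)$ for open balls in $\R^{n+k}$ and $\R^m$, omitting the centre when it is $0$. Points of the half-space $H:=[0,\infty)\times\R^m$ are written $z=(r,y)$, and for $p\in\R^m$ we set $B_s^+(p):=\{z\in H:|z-(0,p)|<s\}$. This set contains its flat boundary. The indices $a,b\in\{1,\dotsc,m\}$ refer to the variables $y$. For an $n$-plane $P$ we let $\Pi(P)$ be the $m\times m$ block, in these variables, of the orthogonal projection onto $P^\perp$. Thus $\Pi(P)\geq0$, and $\Pi(P)=0$ exactly when $P$ contains the spine. The cone $\BC$ is fixed until Section \ref{sec:rigid}. Constants $c,C>0$ depend only on $\BC$ and on the class $\CV$ introduced below.

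\subsection{Some Varifold Preliminaries}

We use without comment the monotonicity formula, the constancy theorem, the stratification of the singular set, and Allard's compactness and regularity theorems \cite{allard,gmt}. The first variation formula holds for compactly supported Lipschitz vector fields, by mollification. In Section \ref{sec:rigid} we also need the following results.
\begin{enumerate}
\item[(P1)] \cite{aa} A stationary integral $1$-varifold in a Riemannian manifold is a locally finite union of geodesic arcs with integer multiplicities.
\item[(P2)] \cite{simon} A stationary integral varifold which is sufficiently close in a ball to a multiplicity one triple junction cone has a triple junction singularity, that is, a classical singularity of density $3/2$.
\item[(P3)] \cite{white} Call an integral varifold a \emph{cycle mod $2$} if the flat chain obtained by reducing its multiplicities mod $2$ has no boundary. A limit of stationary cycles mod $2$ is a cycle mod $2$.
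\end{enumerate}

\subsection{Graphs over a Classical Cone}

Let $\pi_i$ be the orthogonal projection of $\R^{k+1}$ onto $\w_i^\perp$, and put $W:=\bigoplus_i\w_i^\perp$. The map $\iota:\R^{k+1}\to W$, $\iota\xi:=(\pi_i\xi)_i$, is injective since the $\w_i$ do not lie on a line. Fix $\Lambda$ with $|\xi|\leq\Lambda\max_i|\pi_i\xi|$ for all $\xi$. Let $W_0$ be the image of $\iota$, and fix a linear map $L:W\to\R^{k+1}$ with $L\iota=\id$. For $u\in W$ set
$$T_iu:=u_i+(\w_i\cdot Lu)\w_i,\qquad\text{so that }T_i\iota\xi=\xi.$$
A $W$-valued function $u$ on a subset of $H$ is \emph{admissible} if it takes values in $W_0$ on $\{r=0\}$. The maps
$$\Phi^u_i(r,y):=(r\w_i+T_iu(r,y),\,y)$$
then agree on $\{r=0\}$. When $\Lip u$ is small, $M_u$ denotes the sum of their images, as a varifold. Adding $\iota\xi$ to $u$ translates $M_u$ by $(\xi,0)$. The \emph{reflection} of an admissible function is its extension to $r<0$ which is even in the $W_0$ component and odd in the $W_0^\perp$ component. Reflecting and mollifying approximates admissible functions by smooth admissible functions.

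Let $J_i(q)$ and $P_i(q)$ be the Jacobian and the tangent plane of $\Phi_i^u$ at a point where $Du=q=(q_r,q_y)$. Then $J_i(Du)=1+\w_i\cdot L\del_ru+\frac12|Du_i|^2+O(|Du|^3)$. As $\sum_i\w_i=0$,
$$F(q):=\sum_iJ_i(q)-Q=\tfrac12|q|^2+O(|q|^3).$$
We fix a small $\eta_0=\eta_0(\BC)>0$ and cut off the cubic remainder radially in $\{\eta_0\leq|q|\leq2\eta_0\}$. Thus $F$ is smooth and even in $q_y$, is given by the above formula for $|q|\leq\eta_0$, and satisfies
\begin{equation}\label{E:convex}
|D^2F-I|\leq C\eta_0\leq\tfrac1{10}.
\end{equation}
Put $\mathsf S_{ab}(q):=D_{q_a}F(q)\cdot q_b$. If $G$ is the metric induced by $\Phi_i^u$, then $D_{q_a}J_i\cdot q_b$ and $J_i\Pi_{ab}(P_i)$ both equal $J_i(I_{ab}-G^{ab})$. Using also the evenness of $F$ and \eqref{E:convex}, we get for $|q|\leq\eta_0$
\begin{equation}\label{E:S}
\mathsf S(q)=\sum_iJ_i(q)\Pi(P_i(q))\geq0,\qquad\tr\mathsf S(q)\geq\tfrac12|q_y|^2.
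\end{equation}

A family $Z=(Z_i)_{i=1}^Q$ of Lipschitz maps on $H$ is \emph{compatible} if the $Z_i$ agree on $\{r=0\}$. Fix a smooth partition of unity $(\vartheta_i)$ on $S^k$ with $\vartheta_i(\w_i)=1$, and put
$$\CE Z(x,y):=\sum_i\vartheta_i(x/|x|)Z_i(|x|,y).$$
Then $\CE Z(r\w_i,y)=Z_i(r,y)$. By compatibility, the local Lipschitz constant of $\CE Z$ at $(x,y)$ is at most $C$ times the Lipschitz constant of $Z$ near $[0,|x|]\times\{y\}$.

Let $u$ be admissible with $|Du|<\eta_0$, and let $Z$ be compatible, $\R^{n+k}$-valued and compactly supported. We write $\CA_u(Z)$ for the derivative at $t=0$ of the total area of the maps $\Phi_i^u+tZ_i$. A Lipschitz vector field $g=(g^r,g^y)$ on $H$ is \emph{tangential} if $g^r=0$ on $\{r=0\}$. For compactly supported admissible $\varphi$ and tangential $g$ we have
\begin{align}
\CA_u\big((T_i\varphi,0)_i\big)&=\int DF(Du)\cdot D\varphi,\label{E:outer}\\
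\CA_u\big((g^r\w_i,g^y)_i\big)&=I(u,g):=\int F(Du)\dv g-DF(Du)\cdot(Du\,Dg).\label{E:inner}
\end{align}
The first identity is the definition of $F$. For smooth $u$ the second follows from the first with $\varphi=Du\,g$, because $\CA_u$ vanishes on the family $D\Phi_i^ug=(g^r\w_i,g^y)+(T_i(Du\,g),0)$. It extends to Lipschitz $u$ by approximation.

An admissible $u\in W^{1,2}$ is a \emph{solution} if $\int DF(Du)\cdot D\varphi=0$ for all compactly supported admissible $\varphi$.

\begin{lemma}\label{lem:reg}
Let $u$ be a solution on $B_1^+$ with $\|Du\|_{L^2}\leq1$. Then $u$ is smooth on $B_1^+$, and its first order Taylor polynomial at any point of $\{r=0\}$ is a solution. For $t<1$ and every affine solution $\ell$ with $|D\ell|\leq1$,
\begin{equation}\label{E:schauder}
\|u-\ell\|_{C^2(B_t^+)}\leq C(t)\|u-\ell\|_{L^2(B_1^+)}.
\end{equation}
Moreover $\CA_u(Z)=0$ for all compatible $Z$ with compact support in $\{|Du|<\eta_0\}$.
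\end{lemma}

\begin{proof}
The difference quotients of $u$ in the directions $y$ are admissible. After reflection they solve, in a full ball, a divergence form system whose coefficients are within $C\eta_0$ of the identity. For small $\eta_0$, perturbing the Calder\'on--Zygmund estimate \cite{meyers} gives $D\del_au\in L^{2n}_{\rm loc}$. The equation then gives $\del_r^2u\in L^{2n}_{\rm loc}$, so $u\in C^{1,1/2}_{\rm loc}(B_1^+)$ with estimates. The boundary conditions are $u\in W_0$ and $D_{q_r}F(Du)\perp W_0$. They come from a coercive form, so Schauder theory \cite[Chapter 6]{morrey} gives smoothness with uniform local bounds. It also gives \eqref{E:schauder}, as $u-\ell$ solves the linear problem with coefficients $\int_0^1D^2F(D\ell+t(Du-D\ell))\,dt$. The Taylor polynomial inherits both boundary conditions.

The map $(\varphi,(t_i))\mapsto(T_i\varphi+t_i(\w_i+T_i\del_ru))_i$ is an isomorphism $W\times\R^Q\to(\R^{k+1})^Q$ when $Du=0$, and hence when $|Du|<\eta_0$. So we may write $Z_i=D\Phi_i^ug_i+(T_i\varphi,0)$, where $g_i^y$ is the $y$ component of $Z_i$. On $\{r=0\}$, compatibility and $T_i\iota=\id$ give $\varphi\in W_0$ and $g_i^r=0$. Thus neither term contributes to $\CA_u(Z)$.
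\end{proof}

\subsection{Classes of Varifolds}

It is convenient to dilate by a factor of $50$. Let $\CV$ be any collection of stationary integral $n$-varifolds in $B_{100}$. Let $\CV_\eps$ be the set of $V\in\CV$ satisfying \eqref{E:close} with $B_{100}$ in place of $B_2$. If $V_j\in\CV_{\eps_j}$ and $\eps_j\to0$, then $V_j\to\BC$. Indeed, any limit has a constant positive integer multiplicity on each $H_i$, and the mass bound forces these multiplicities to be $1$.

\begin{defn}
The cone $\BC$ is \emph{rigid for $\CV$} if there is no splitting $N$ of $\BC$ such that $N\times\R^m$ is a limit of varifolds $s_j^{-1}(V_j-X_j)$ with $V_j\in\CV$, $X_j\in B_{95}$ and $s_j\to0$.
\end{defn}

Theorem \ref{thm:A} is the case of the following theorem in which $\CV$ contains all stationary integral varifolds.

\begin{theorem}\label{thm:main}
Let $\BC$ be rigid for $\CV$. If $\eps=\eps(\BC,\CV)$ is small and $V\in\CV_\eps$ has a point of density $\geq Q/2$ in $B_{50}$, then conclusion \textnormal{(ii)} of Theorem \ref{thm:A} holds in $B_{50}$.
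\end{theorem}

We assume that $\BC$ is rigid for $\CV$ throughout Sections \ref{sec:neck}--\ref{sec:proof}.

\subsection{Outline of the Proof of Theorem \ref{thm:A}}

In Section \ref{sec:neck} we show that $V$ agrees with a Lipschitz graph $M_v$ outside a tube of variable radius $\delta(y)\geq0$. Rigidity is used only there, to show that the tube is no thicker than it needs to be. Our aim is to prove that $\delta\equiv0$.

In Section \ref{sec:blowup} we compare $V$ with the solution having the boundary values of $v$, and divide by $\int\delta$. In the limit, the tilt in the directions of the spine becomes a matrix-valued measure $S\geq0$ on the spine, and $\tr S$ is comparable to the normalised limit of $\delta\,dy$. Stationarity gives
$$\text{area excess}=-\tr S,\qquad\dv\big((\tr S)I+S\big)=0.$$
The second equation implies that $s^{-n}\tr S(B_s^m)$ cannot decrease as $s\downarrow0$. The first is incompatible with this at a point of density $\geq Q/2$, unless $S=0$. In Section \ref{sec:proof} we prove that $\delta\,dy$ is doubling, which allows us to iterate these statements for $V$ itself.

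\section{The Neck Decomposition}\label{sec:neck}

\subsection{Graphical Representation away from the Necks}

\begin{prop}\label{prop:neck}
There are $\eps_0>0$ and $K\geq100$ with the following property. For each $V\in\CV_\eps$ with $\eps\leq\eps_0$, there are a function $\delta:B_{90}^m\to[0,\infty)$ and an admissible function $v$ on $[0,1)\times B_{90}^m$ such that, with
$$\CT:=\{|x|<1,\ |y|<90\},\qquad\CK:=\CT\cap\{|x|<\delta(y)\},\qquad\Psi:=\id+\big(\CE(T_iv)_i,0\big),$$
the following hold.
\begin{enumerate}
\item[(a)] $\Lip\delta\leq\frac1{100}$, $\Lip v\leq\eta_0/2$ and $\Lip(\Psi-\id)\leq\frac1{10}$. Also $\sup\delta+\sup|v|\to0$ as $\eps\to0$, uniformly in $V$.
\item[(b)] $V=M_v$ on $\Psi(\CT\setminus\CK)$, and $\Theta_V\leq1$ on $\Psi(\CT\cap\{|x|>\delta(y)\})$.
\item[(c)] If $G\geq0$ is a Borel function on $\Psi(\CK)$ vanishing for $|y|>85$, then
$$\int_{\Psi(\CK)}G\,d(\|V\|+\|M_v\|)\leq C\int\delta(y)\sup\{G(x',y'):|y'-y|<\delta(y)\}\,dy.$$
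\item[(d)] If $y_0\in B_{80}^m$ and $\delta(y_0)>0$, there is a point $y_*$ such that $\delta(y)>|y-y_0|/100$ on the segment $[y_0,y_*]$ and, with $\delta_*:=\delta(y_*)$,
\begin{equation}\label{E:coercive}
\delta_*^n\leq K\int_{\Psi(\CK)\cap\{|y-y_*|<K\delta_*\}}\tr\Pi(P)\,dV(X,P)+K\int_{B^+_{K\delta_*}(y_*)\cap\{r>\delta\}}|Dv|^2.
\end{equation}
\end{enumerate}
\end{prop}

Note that $\Psi$ preserves $y$ and that $\Psi(r\w_i,y)=\Phi_i^v(r,y)$.

\begin{proof}
Fix $\eta=\eta(\BC)>0$, much smaller than $\eta_0$ and than the angles between the $\w_i$. In expressions of the form $C\eta$, the constant $C$ does not depend on $\eta$.

\textbf{Step 1: The stopping radius.} Say that $V$ is \emph{graphical at} $(\xi,y,s)$ if, in the region $\{(x,y'):s/4<|x-\xi|<3s,\ |y'-y|<s\}$, it is the sum of the multiplicity one graphs
$$\{(\xi+t\w_i+f_i(t,y'),y')\},\qquad i=1,\dotsc,Q,$$
of $C^1$ functions $f_i:(s/8,4s)\times B_s^m(y)\to\w_i^\perp$ with $|f_i|\leq\eta s$ and $|Df_i|\leq\eta$. A \emph{chain} of length $J$ at $y\in B_{90}^m$ is a sequence $\xi_0=0,\xi_1,\dotsc,\xi_J$ such that $V$ is graphical at each $(\xi_j,y,2^{-j})$ and $|\xi_{j+1}-\xi_j|\leq\Lambda\eta2^{-j}$. Let $\rho(y)$ be the infimum of $2^{-J}$ over all chains at $y$. By Allard's theorem the zero sequence is a chain of length $J(\eps)$ at every $y$, where $J(\eps)\to\infty$ as $\eps\to0$.

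If $(\xi_j)$ and $(\xi_j')$ are chains of length at least $J$ at $y$ and $y'$, and $|y-y'|<2^{-J}$, then
\begin{equation}\label{E:chains}
|\xi_j-\xi_j'|\leq2\Lambda\eta2^{-j}\qquad\text{for }j\leq J.
\end{equation}
Indeed, the bound for $j-1$ gives $|\xi_j-\xi_j'|\leq8\Lambda\eta2^{-j}$. Hence the point of the $i^{\rm th}$ graph of the first family over $(2^{-j},y)$ lies on the $i^{\rm th}$ graph of the second. So $|\pi_i(\xi_j-\xi_j')|\leq2\eta2^{-j}$ for every $i$, which gives the bound for $j$.

If $\rho(y)>0$, let $\xi(y)$ be the last term of a longest chain at $y$. If $\rho(y)=0$, let $\xi(y)$ be the limit of the last terms of longer and longer chains, which exists by \eqref{E:chains}. Then $|\xi_j-\xi(y)|\leq C\eta2^{-j}$ for every chain at $y$, and \eqref{E:chains} gives
$$|\xi(y)-\xi(y')|\leq C_*\eta\big(\rho(y)+\rho(y')+|y-y'|\big)$$
with $C_*=C_*(\BC)$. Define $\delta$, and the components of a map $\gamma:B_{90}^m\to\R^{k+1}$, by
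$$\delta(y):=\sup_{y'}\Big(10\rho(y')-\frac{|y-y'|}{100}\Big),\qquad\gamma^l(y):=\inf_{y'}\Big(\xi^l(y')+C_*\eta\big(\rho(y')+|y-y'|\big)\Big).$$
Then $\delta\geq10\rho$, $\Lip\delta\leq\frac1{100}$, $\Lip\gamma\leq C\eta$ and $|\gamma-\xi|\leq C\eta\rho$. Both $\delta$ and $\gamma$ tend to $0$ uniformly with $\eps$.

\textbf{Step 2: The function $v$.} The chains at $y$ show that, for $\delta(y)/10<t\leq3/2$, there is exactly one point of $\spt\|V\|$ of the form
$$(\gamma(y)+t\w_i+f_i(t,y),y),\qquad f_i(t,y)\perp\w_i,\quad|f_i(t,y)|\leq\sqrt\eta\,t,$$
and that in fact $|f_i|\leq C\eta t$. They also show that every point of $\spt\|V\|$ with $\delta(y)/5<|x-\gamma(y)|<5/4$ has this form. Near such a point $V$ is a multiplicity one $C^1$ graph over the plane of $H_i$, with gradient at most $\eta$. Hence $f_i$ is locally Lipschitz, with $|Df_i|\leq C\eta$.

Multiply $f_i$ by a fixed smooth function of $t/\delta(y)$ which is $0$ for $t\leq\delta/4$ and $1$ for $t\geq\delta/2$, and extend by $0$ for $t\leq0$. Where $\delta=0$ and $t>0$, leave $f_i$ unchanged. The resulting function $\hat f_i$ has $\Lip\hat f_i\leq C\eta$. For $0\leq r<4/3$ the contraction principle gives a unique $\tilde v=\tilde v(r,y)\in W$ with $|\tilde v|\leq C\eta r$ and
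$$\tilde v_i=\hat f_i(t_i,y),\qquad t_i:=r+\w_i\cdot L\tilde v.$$
It satisfies $\Lip\tilde v\leq C\eta$. Then $v:=\iota\gamma+\tilde v$ is admissible, $\Lip v\leq C\eta$, and
$$\Phi_i^v(r,y)=(\gamma(y)+t_i\w_i+\hat f_i(t_i,y),y).$$
This gives (a), since $\hat f_i\to0$ uniformly as $\eps\to0$. The distance from $\Psi(x,y)$ to $\Psi(0,y)=(\gamma(y),y)$ lies between $\frac9{10}|x|$ and $\frac{11}{10}|x|$. So the cut-off has no effect on $\Psi(\CT\setminus\CK)$, and (b) follows, as $\Psi(\{x=0\})$ is $\mathcal H^n$-null.

By the monotonicity formula, $\Psi(\CK)\cap\{|y'-y|<\delta(y)\}$ has $(\|V\|+\|M_v\|)$-measure at most $C\delta(y)^n$. If $\delta(y')>0$ and $|y'|\leq85$, then $\int_{\{y:|y-y'|<\delta(y)\}}\delta(y)^{-m}\,dy\geq c$. Now (c) follows from Fubini's theorem.

\textbf{Step 3: Proof of (d).} Choose $y_*$ with $10\rho(y_*)-|y_0-y_*|/100>\delta(y_0)/2$. The claim about the segment follows from the definition of $\delta$. Moreover
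$$10\rho(y_*)\leq\delta_*\leq\delta(y_0)+|y_0-y_*|/100\leq20\rho(y_*).$$
Suppose that no $K$ and $\eps_0$ make \eqref{E:coercive} true. Then it fails with $K=j$ for some $V_j\in\CV_{\eps_j}$ and $y_*=y_j$, where $\eps_j\to0$ so fast that $j\sup\delta_j\to0$. Translate and dilate so that $(\xi(y_j),y_j)=0$ and $\rho(y_j)=1$. Then $V_j$ is graphical at $(0,0,1)$, and
$$\delta_j(y)\leq20+|y|/100,\qquad|v_j(z)|\leq C\eta(1+|z|).$$
Along a subsequence $v_j$ converges locally uniformly, and $V_j$ converges to a stationary integral varifold $V_\infty$ in $\R^{n+k}$.

Since $\tr\Pi(P_i(q))\leq C|q|^2$, the failure of \eqref{E:coercive} and (b) give $\Pi(P)=0$ for $V_\infty$-a.e.\ $(X,P)$. By stationarity $V_\infty$ is then invariant under translations in $y$, so $V_\infty=N\times\R^m$ for a stationary integral $1$-varifold $N$. Also $Dv_j\to0$ in $L^2_{\rm loc}$ on $\{r>20+|y|/100\}$, so on this set $v_j$ converges to a constant $\bar v$ with $|\bar v|\leq C\eta$. Hence, outside a compact set, $N$ is the sum of the multiplicity one rays $\{t\w_i+\bar v_i\}$.

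As $\BC$ is rigid for $\CV$, we must have $N=\xi_\infty+\BC_0$, with $|\xi_\infty|\leq C\eta$. The point of the $i^{\rm th}$ graph of $V_j$ over $(1,0)$ therefore converges to a point of the $i^{\rm th}$ ray of $N$. This gives $|\pi_i\xi_\infty|\leq\eta$ for all $i$, and so $|\xi_\infty|\leq\Lambda\eta$. By Allard's theorem $V_j$ is graphical at $(\xi_\infty,0,\frac12)$ for large $j$. This lengthens a longest chain, a contradiction.
\end{proof}

\subsection{The Equation for the Graph}

We take $\eps_0$ so small that $K\sup\delta<\frac1{10}$. Let $\CD:=(V-M_v)\res\Psi(\CK)$, a difference of two rectifiable varifolds. By (b) and the stationarity of $V$, every Lipschitz vector field $Y$ with compact support in $\Psi(\CT)$ satisfies
\begin{equation}\label{E:defect}
\CA_v\big((Y\circ\Phi_i^v)_i\big)=-\int\dv_PY\,d\CD.
\end{equation}

\begin{lemma}\label{lem:eq}
If $\varphi\in W^{1,2}(H)$ is admissible and supported in $\{r\leq1/2,\ |y|\leq80\}$, then
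$$\Big|\int DF(Dv)\cdot D\varphi\Big|\leq C\int_{\{r<3\delta\}}|D\varphi|.$$
\end{lemma}

\begin{proof}
Reflect $\varphi$. By approximation we may assume that it is smooth, with slightly larger support. Put $h(r,y):=\frac1{10}(3\delta(y)-|r|)_+$ and let $\tilde\varphi(z)$ be the average of $\varphi(z+h(z)\zeta)$ over $\zeta$ in the unit ball of $\R^n$. Then $\tilde\varphi$ is admissible and equals $\varphi$ on $\{h=0\}$. Each map $z\mapsto z+h(z)\zeta$ is uniformly bi-Lipschitz and preserves $\{h>0\}$. Hence $\int|D\tilde\varphi-D\varphi|\leq C\int_{\{h>0\}}|D\varphi|$. As $DF(Dv)$ is bounded, it suffices to estimate $\int DF(Dv)\cdot D\tilde\varphi$.

On $\{|r|<2\delta\}$ the function $h$ is comparable to $\delta$, and $|D\tilde\varphi(z)|$ is at most twice the average of $|D\varphi|$ over the ball of radius $h(z)$ about $z$. So on $\Psi(\CK)\cap\{|y'-y|<\delta(y)\}$, the field $Y:=(\CE(T_i\tilde\varphi)_i,0)\circ\Psi^{-1}$ has local Lipschitz constant at most
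$$C\delta(y)^{-n}\int_{\{h>0\}\cap\{|y'-y|<3\delta(y)\}}|D\varphi|.$$
Now apply \eqref{E:outer}, \eqref{E:defect}, Proposition \ref{prop:neck}(c) and Fubini's theorem.
\end{proof}

\section{The Blow-Up of the Necks}\label{sec:blowup}

For $V\in\CV_{\eps_0}$, $p\in B_{70}^m$, $0<s\leq1/2$ and an affine solution $\ell$, define the scale-invariant quantities
\begin{gather*}
\Delta(p,s):=s^{-n}\int_{B_s^m(p)}\delta,\qquad E(\ell,p,s)^2:=s^{-n-2}\int_{B_s^+(p)}|v-\ell|^2,\\
\alpha(p,s):=s^{-1}\Big(\osc_{B_s^+(p)}v+\sup_{B_s^m(p)}\delta\Big).
\end{gather*}

\subsection{Construction of the Blow-Up}\label{sec:construction}

Consider $V_j\in\CV_{\eps_0}$ and $(p_j,s_j)$ with $\alpha(p_j,s_j)\to0$ and $\Delta(p_j,s_j)>0$. Translate and dilate so that $p_j=0$, $s_j=1$ and $\sup_{B_1^+}|v_j|\to0$. We drop the index $j$, pass to subsequences freely, and use $o(\cdot)$ for $j\to\infty$. Put $\Delta:=\Delta(0,1)$, so that $\Delta\to0$, and let $\sigma$ be the limit of the measures $\Delta^{-1}\delta\,dy$ on $B_1^m$.

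Let $u$ minimise $\int_{B_1^+}F(Du)$ among admissible functions which equal $v$ on the curved part of $\del B_1^+$, and put $w:=v-u$. Thus $u$ is a solution.

\begin{lemma}\label{lem:w}
We have $\int|Dw|^2\leq C\Delta$ and $\int|w|^2=o(\Delta)$, and $u\to0$ in $C^2_{\rm loc}(B_1^+)$. For $\psi\in C_c^1(B_1^+)$,
\begin{equation}\label{E:conc}
\limsup\Delta^{-1}\int\psi^2|Dw|^2\leq C\int\psi(0,y)^2\,d\sigma(y).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:eq}, each admissible $\varphi$ vanishing on the curved boundary satisfies
\begin{equation}\label{E:weq}
\Big|\int\big(DF(Dv)-DF(Du)\big)\cdot D\varphi\Big|\leq C\int_{B_1^+\cap\{r<3\delta\}}|D\varphi|.
\end{equation}
The last domain has measure at most $3\Delta$. Taking $\varphi=w$ and using \eqref{E:convex} gives $\int|Dw|^2\leq C\Delta$. In particular $u\to0$ in $L^2$, and hence in $C^2_{\rm loc}$ by \eqref{E:schauder}.

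The bounded matrices $\int_0^1D^2F(Du+tDw)\,dt$ therefore tend to $I$ in $L^2$. For fixed smooth $\varphi$ the right side of \eqref{E:weq} is $O(\Delta)$. So any weak $W^{1,2}$ limit $w_\infty$ of $\Delta^{-1/2}w$ satisfies $\int Dw_\infty\cdot D\varphi=0$. By approximation we may take $\varphi=w_\infty$, and so $w_\infty=0$. Rellich's theorem gives $\int|w|^2=o(\Delta)$. Finally, the choice $\varphi=\psi^2w$ gives
$$\int\psi^2|Dw|^2\leq C\int_{\{r<3\delta\}}\psi^2+C\int|D\psi|^2|w|^2,$$
and \eqref{E:conc} follows.
\end{proof}

Thus $\Delta^{-1}|Dw|^2$ concentrates on $\{r=0\}$, and $|Dw|<\eta_0$ on compact subsets of $B_1^+$ for large $j$. Note that $u$ may be far larger than $\Delta^{1/2}$. The next lemma says that it nevertheless drops out of the first variation, provided that we use variations which are tangent to $M_u$.

\begin{lemma}\label{lem:poho}
Let $g=g_j$ be tangential vector fields with uniformly bounded Lipschitz constants, supported in a fixed compact subset of $B_1^+$. Then
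$$\CA_v\big((D\Phi_i^ug)_i\big)=I(w,g)+o(\Delta).$$
\end{lemma}

\begin{proof}
The function $Du\,g$ is admissible. By \eqref{E:outer} and \eqref{E:inner}, the left side equals $I(v,g)+\int DF(Dv)\cdot D(Du\,g)=\int G(z,Dw)\,dz$, where
$$G(z,q):=F(Du+q)\dv g-DF(Du+q)\cdot(q\,Dg)+DF(Du+q)\cdot(g\cdot\nabla)Du.$$
Expand $G$ in $q$. The term of order zero is $\dv(F(Du)g)$, which has integral zero. For smooth $w$ and $g$, the term of order one at $q=Dw$ equals
$$\dv\big((DF(Du)\cdot Dw)\,g\big)-DF(Du)\cdot D(Dw\,g).$$
Its integral vanishes, as $u$ is a solution and $Dw\,g$ is admissible. Since this term involves only first derivatives of $w$ and $g$, its integral vanishes in the Lipschitz case too. Finally, as $u\to0$ in $C^2_{\rm loc}$, the second $q$-derivatives of $G$ differ by $o(1)$ from those of $F(q)\dv g-DF(q)\cdot(q\,Dg)$, uniformly for $|q|\leq\eta_0$. The latter function and its first derivatives vanish at $q=0$. So the Taylor remainder has integral $I(w,g)+o(1)\int|Dw|^2$.
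\end{proof}

\subsection{The Limiting Stress}

Given $\zeta\in C_c(B_1^m)$, put $\psi(r,y):=\chi(r)\zeta(y)$. Here $\chi$ is a non-negative cut-off, equal to $1$ near $0$, chosen so that $\psi$ has compact support in $B_1^+$. By Lemma \ref{lem:w} and Proposition \ref{prop:neck}(c), there are a signed measure $\mu$ and a matrix-valued measure $S$ on $B_1^m$ such that
\begin{align*}
\int\zeta\,d\mu&=\lim\Delta^{-1}\Big(\int\psi F(Dw)+\int\zeta(y)\,d\CD\Big),\\
\int\zeta\,dS&=\lim\Delta^{-1}\Big(\int\psi\,\mathsf S(Dw)+\int\zeta(y)\Pi(P)\,d\CD\Big).
\end{align*}
They do not depend on $\chi$, and their total variations are at most $C\sigma$. Put $\nu:=\tr S$.

\begin{prop}\label{prop:stress}
The measure $S$ is symmetric and non-negative, and:
\begin{enumerate}
\item[(i)] $\mu=-\nu$;
\item[(ii)] $\dv(\nu I+S)=0$ in $B_1^m$;
\item[(iii)] $s\mapsto s^{-n}\nu(B_s^m)$ is non-increasing on $(0,1)$;
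\item[(iv)] $c\sigma\leq\nu\leq C\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{E:S}, $M_v$ contributes $-\int_{\{r<\delta\}}\zeta\,\mathsf S(Dv)$ to $\int\zeta\,\Pi\,d\CD$. Since $\mathsf S(Dv)-\mathsf S(Dw)\to0$ locally uniformly,
\begin{equation}\label{E:Spos}
\int\zeta\,dS=\lim\Delta^{-1}\Big(\int_{\{r>\delta\}}\psi\,\mathsf S(Dw)+\int_{\Psi(\CK)}\zeta\,\Pi(P)\,dV\Big).
\end{equation}
Hence $S$ is symmetric and non-negative. We now use \eqref{E:defect} with three vector fields, taking $\zeta$ smooth. We shall use two remarks repeatedly. First, a field whose Lipschitz constant is $o(1)$, supported over a fixed compact subset of $B_1^m$, contributes $o(\Delta)$ to the right side of \eqref{E:defect}. Secondly, $\int r|Dw|^2=o(\Delta)$ on compact subsets of $B_1^+$, by \eqref{E:conc}.

\textbf{Step 1: Dilations of the cross-section.} Let $g:=(r\psi,0)$ and
$$Z_i:=D\Phi_i^ug+(T_i(\psi w),0)=\psi\,(r\w_i+T_iv,0)+(T_i\varphi,0),\qquad\varphi:=\psi\,(r\del_ru-u).$$
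Then $\varphi$ is admissible and $\Lip\varphi\to0$. Writing $\Psi^{-1}(x,y)=(x',y)$, we have $Z_i=Y\circ\Phi_i^v$ for
$$Y(x,y):=\psi(|x'|,y)\,(x,0)+\big(\CE(T_i\varphi)_i(x',y),0\big).$$
On $\Psi(\CK)$ the first term is $\zeta(y)(x,0)$, and $x\to0$ uniformly there. So $\dv_PY=\zeta\,(1+\tr\Pi(P))+o(1)$ on $\Psi(\CK)$.

By Lemma \ref{lem:poho},
$$\CA_v\big((D\Phi_i^ug)_i\big)=\int\psi\big(F(Dw)-D_{q_r}F(Dw)\cdot\del_rw\big)+o(\Delta).$$
Next, $|DF(Dv)-DF(Du)-DF(Dw)|\leq C|Du||Dw|$. As $u$ is a solution and $\int|w|^2=o(\Delta)$,
$$\CA_v\big((T_i(\psi w),0)_i\big)=\int\big(DF(Dv)-DF(Du)\big)\cdot D(\psi w)=\int\psi\,DF(Dw)\cdot Dw+o(\Delta).$$
Adding these, \eqref{E:defect} becomes
$$\int\psi\,(F+\tr\mathsf S)(Dw)+\int\zeta\,(1+\tr\Pi)\,d\CD=o(\Delta),$$
which is (i).

\textbf{Step 2: Variations along the spine.} Let $f\in C_c^\infty(B_1^m;\R^m)$, $g:=(0,\chi(r)f(y))$ and $Y:=\CE(D\Phi_i^ug)_i\circ\Psi^{-1}$. As $\Psi$ preserves $y$, on $\Psi(\CK)$ the field $Y$ is the sum of $(0,f(y))$ and a field with Lipschitz constant $o(1)$. So \eqref{E:defect} and Lemma \ref{lem:poho} give
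$$\int\chi\big(F(Dw)\dv f-\mathsf S(Dw):Df\big)+\int\big(\dv f-\Pi(P):Df\big)\,d\CD=o(\Delta).$$
Thus $\dv(\mu I-S)=0$, and (ii) follows from (i).

Test (ii) with $f=\phi(t)y$, where $t=|y|/s$ and $\phi$ is a non-increasing cut-off which is constant near $0$. Since $m+1=n$, we get, with $e=y/|y|$,
$$\int\big(n\phi(t)+t\phi'(t)\big)\,d\nu=-\int t\phi'(t)\,e_ae_b\,dS_{ab}\geq0.$$
This says that $s^{-n}\int\phi(|y|/s)\,d\nu$ is non-increasing in $s$. Letting $\phi$ increase to the indicator function of $[0,1)$ proves (iii).

\textbf{Step 3: Variations away from the necks.} Let $\zeta\geq0$ and $g:=((r-\delta(y))_+\psi,0)$. The field $\CE(D\Phi_i^ug)_i\circ\Psi^{-1}$ vanishes on the open set $\Psi(\CK)$. Hence $I(w,g)=o(\Delta)$, that is,
$$\int_{\{r>\delta\}}\psi\Big(F(Dw)-D_{q_r}F(Dw)\cdot\del_rw+\del_a\delta\,D_{q_a}F(Dw)\cdot\del_rw\Big)=o(\Delta).$$
By \eqref{E:convex} and $|D\delta|\leq\frac1{100}$, the bracket is at most $\frac23|Dw|^2-|\del_rw|^2=|D_yw|^2-\frac13|Dw|^2$. Together with \eqref{E:S} and \eqref{E:Spos} this gives
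\begin{equation}\label{E:equi}
\limsup\Delta^{-1}\Big(\int_{\{r>\delta\}}\psi|Dw|^2+\int_{\Psi(\CK)}\zeta\tr\Pi\,dV\Big)\leq6\int\zeta\,d\nu.
\end{equation}

\textbf{Step 4: The lower bound in (iv).} Let $O\Subset B_1^m$ be open, and let $\zeta\geq0$ equal $1$ near $\overline O$. For each $y_0\in O$ with $\delta(y_0)>0$ take $y_*$ as in Proposition \ref{prop:neck}(d). Since $\sup_{B_1^m}\delta\to0$, the inequality on the segment shows that $|y_*-y_0|\to0$ and $\delta_*\to0$, uniformly in $y_0$. It also shows that $y_0\in B^m_{K\delta_*}(y_*)$. As $|Dv|^2\leq2|Dw|^2+o(1)$ locally uniformly, for large $j$ we may replace $Dv$ by $Dw$ in \eqref{E:coercive}, at the cost of a factor $4$.

By Vitali's lemma, choose a disjoint family of the balls $B^m_{K\delta_*}(y_*)$ whose five-fold enlargements cover $O\cap\{\delta>0\}$. The integral of $\delta$ over each enlargement is at most $C\delta_*^n$. Summing \eqref{E:coercive} and using \eqref{E:equi}, we get $\sigma(O)\leq C\int\zeta\,d\nu$. Hence $\sigma\leq C\nu$.
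\end{proof}

\subsection{Estimates at the Varifold Level}

\begin{corollary}\label{cor:est}
There is $C_1\geq1$ with the following property. For all $\theta\in(0,\frac1{100})$ and $\kappa>0$ there is $\alpha_0>0$ such that, if $V\in\CV_{\eps_0}$, $\alpha(p,s)\leq\alpha_0$, and $\ell$ is an affine solution with $|D\ell|\leq1$, then with $E:=E(\ell,p,s)$ and $\Delta:=\Delta(p,s)$:
\begin{enumerate}
\item[(i)] $\Delta(p,t's)\leq C_1\Delta(p,ts)+\kappa\Delta$ whenever $\theta/2\leq t\leq t'\leq1/2$;
\item[(ii)] for each $p'\in B^m_{s/4}(p)$ there is an affine solution $\ell'$ with
$$|D\ell'-D\ell|\leq C_1E+\kappa\Delta^{1/2},\qquad E(\ell',p',\theta s)\leq C_1\theta E+\kappa\Delta^{1/2};$$
\item[(iii)] if $V$ has a point of density $\geq Q/2$ in $\Psi(\CT)\cap\{y=p\}$, then $\Delta(p,s/2)\leq C_1E^2+\kappa\Delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\Delta=0$, then (i) and (iii) are trivial, and (ii) follows from Lemmas \ref{lem:eq} and \ref{lem:reg}. Otherwise we argue by contradiction. It suffices to prove each estimate, with $o(1)$ in place of $\kappa$, along a subsequence of any sequence as in Section \ref{sec:construction}.

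For (i) we may assume that $t_j\to t$ and $t_j'\to t'$. By Proposition \ref{prop:stress}(iii) and (iv),
$$\limsup\frac{\Delta(0,t_j')}\Delta\leq C(t')^{-n}\nu(B^m_{3t'/2})\leq Ct^{-n}\nu(B^m_{t/2})\leq C\liminf\frac{\Delta(0,t_j)}\Delta.$$

For (ii) let $\ell'$ be the first order Taylor polynomial of $u$ at $(0,p')$, and put $e:=\sup_{B^+_{7/8}}|D^2u|$. By \eqref{E:schauder} and Lemma \ref{lem:w},
\begin{equation}\label{E:e}
|D\ell'-D\ell|+e\leq CE+o(\Delta^{1/2}).
\end{equation}
Also $E(\ell',p',\theta)\leq C\theta e+\theta^{-1-n/2}\|w\|_{L^2}$. This proves (ii).

In (iii), Proposition \ref{prop:neck}(b) shows that the given point is within $2\delta(0)$ of $\Psi(0)$. So we may take it to be the origin and still have $\sup_{B_1^+}|v|\to0$. Let $\phi=\phi(|X|)$ be smooth and non-increasing, equal to $1$ on $B_{5/8}$ and to $0$ outside $B_{3/4}$. For a small admissible function $f$ put $\CM(f):=\int\phi\,d\|M_f\|$. For the functions used below, this involves only their values on $B^+_{7/8}$. The monotonicity formula at the origin gives
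\begin{equation}\label{E:mass1}
\CM(0)\leq\int\phi\,d\|V\|=\CM(v)+\int\phi\,d\CD.
\end{equation}
Let $\ell'$ now be the Taylor polynomial of $u$ at $0$. We compare $\CM(v)$ with $\CM(0)$ by way of $\ell'$ and $u$.

By Lemma \ref{lem:reg}, $M_{\ell'}$ is a stationary sum of $Q$ half-planes whose common boundary contains $X_0:=(Lu(0),0)$. On the $i^{\rm th}$ half-plane the normal component $X^\perp$ of $X$ equals that of $X_0$. As $D\ell'\to0$, its length is at least $c|u(0)|$ for some $i$. The monotonicity formula between the radii $t\leq1$ and $\infty$ gives
$$t^{-n}\|M_{\ell'}\|(B_t)=\|\BC\|(B_1)-\int_{\{|X|>t\}}\frac{|X^\perp|^2}{|X|^{n+2}}\,d\|M_{\ell'}\|\leq\|\BC\|(B_1)-c|u(0)|^2.$$
Hence $\CM(\ell')\leq\CM(0)-c|u(0)|^2$.

Let $f$ be $\ell'$ or $u$. As $\CA_f=0$, only the normal component of $\nabla\phi$ contributes to the derivative of $\CM$ at $f$. This component is at most $C|X^\perp|\leq C|f-Df\,z|\leq C(|u(0)|+e)$. Thus, for admissible $\varphi$,
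$$|D\CM(f)\varphi|\leq C(|u(0)|+e)\|\varphi\|_{L^2(B_{7/8}^+)}.$$
Taylor expansion at $\ell'$ now gives $\CM(u)\leq\CM(\ell')+C(|u(0)|+e)e$. In the Taylor expansion of $\CM(u+w)$ at $u$, the integrand of the remainder is
$$\sum_i\phi(\Phi_i^u)\big(J_i(Du+Dw)-J_i(Du)-DJ_i(Du)\cdot Dw\big)+O(|w||Dw|+|w|^2).$$
By Lemma \ref{lem:w} its integral is $\int\phi(|z|)F(Dw)+o(\Delta)$. Inserting all of this into \eqref{E:mass1}, we obtain
$$0\leq-c|u(0)|^2+C(|u(0)|+e)(e+\|w\|_{L^2})+\Delta\int\phi\,d\mu+o(\Delta).$$
Since $\mu=-\nu$, Young's inequality and \eqref{E:e} give $\Delta\int\phi\,d\nu\leq CE^2+o(\Delta)$. On the other hand $\Delta(0,\frac12)\leq C\Delta\int\phi\,d\nu+o(\Delta)$, by Proposition \ref{prop:stress}(iv). This proves (iii).
\end{proof}

\section{Doubling and Proof of Main Theorem}\label{sec:proof}

Fix $\theta\in(0,\frac1{100})$ with $C_1\theta^{1/2}\leq\frac14$. Then fix $\kappa>0$, small in terms of $n$, $C_1$ and $\theta$, and let $\alpha_0$ be given by Corollary \ref{cor:est}. Since $v$ and $\delta$ are uniformly Lipschitz, there is $\eps_1\in(0,1)$ such that
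\begin{equation}\label{E:interp}
|D\ell|+E(\ell,p,s)+\Delta(p,s)^{1/2}\leq\eps_1\quad\Longrightarrow\quad\alpha(p,s)\leq\alpha_0/4.
\end{equation}

\begin{lemma}[Doubling]\label{lem:doubling}
If $\eps$ is small and $V\in\CV_\eps$, then $\Delta(p,\theta)\leq2C_1\Delta(p,\theta/2)$ for all $p\in B_{60}^m$.
\end{lemma}

\begin{proof}
For $\tau>0$ define $\Delta_\tau$ as $\Delta$, with $\delta+\tau$ in place of $\delta$. Thus $\Delta_\tau(p,s)=\Delta(p,s)+c_m\tau/s$, where $c_m$ is the volume of $B_1^m$. The added term decreases in $s$, so Corollary \ref{cor:est}(i) holds for $\Delta_\tau$. Call $(p,s)$ \emph{steep} if
$$\Delta_\tau(p,2\theta s)>2C_1\Delta_\tau(p,\theta s).$$

Suppose that $(p,s)$ is steep and that $\alpha(p,s)\leq\alpha_0/4$. Then Corollary \ref{cor:est}(i) applies at $(p,\tilde s)$ for $\tilde s\in\{s,s/4\}$. Comparing the radii $\theta s$ and $2\theta s$ gives $\Delta_\tau(p,2\theta s)\leq2\kappa\Delta_\tau(p,\tilde s)$. Comparing $2\theta s$ and $\tilde s/2$ then gives
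\begin{equation}\label{E:steep}
\Delta_\tau(p,\tilde s/2)\leq3C_1\kappa\,\Delta_\tau(p,\tilde s)\qquad\text{for }\tilde s\in\{s,s/4\}.
\end{equation}

We claim that $(p',\theta s)$ is steep for some $p'\in B^m_{s/4}(p)$. If not, the measure $(\delta+\tau)\,dy$ is doubling, with constant $2^{n+1}C_1$, on every ball of radius $\theta^2s$ centred in $B^m_{s/4}(p)$. Join each such ball to $B^m_{\theta^2s}(p)$ in at most $\theta^{-2}$ steps of length at most $\theta^2s$. Covering $B^m_{s/4}(p)$ by such balls, we find that $\Delta_\tau(p,s/4)\leq C(n,C_1,\theta)\Delta_\tau(p,s/8)$. As $\Delta_\tau>0$ and $\kappa$ is small, this contradicts \eqref{E:steep}.

For this $p'$, \eqref{E:steep} with $\tilde s=s$ gives $\Delta_\tau(p',\theta s)\leq\theta^{-n}\Delta_\tau(p,s/2)\leq\frac1{16}\Delta_\tau(p,s)$. Put $\Xi:=E+\Delta_\tau^{1/2}$. Given an affine solution $\ell$ with $|D\ell|\leq1$, Corollary \ref{cor:est}(ii) now provides $\ell'$ with
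\begin{equation}\label{E:Xi}
\Xi(\ell',p',\theta s)\leq\tfrac12\Xi(\ell,p,s),\qquad|D\ell'-D\ell|\leq C_1\Xi(\ell,p,s).
\end{equation}

Suppose that the lemma fails at $p$. If $\eps$ and then $\tau$ are small, then $(p,\frac12)$ is steep and $(2C_1+1)\Xi(0,p,\frac12)\leq\eps_1$. By \eqref{E:interp} and \eqref{E:Xi} we can repeat the above step indefinitely. We obtain $p_j\in B^m_{61}$ with $\Delta_\tau(p_j,\theta^j/2)\to0$. But $\Delta_\tau(p_j,\theta^j/2)\geq2c_m\tau\theta^{-j}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Theorem \ref{thm:A}]
Let $(x_0,p)\in B_{50}$ have density $\geq Q/2$. For small $\eps$, Allard's theorem shows that $V$ is a sum of smooth multiplicity one graphs over the $H_i$ in $B_{95}\cap\{|x|>\frac14\}$. In particular $(x_0,p)\in\Psi(\CT)$.

Put $s_j:=\theta^{j+1}$, $\Delta_j:=\Delta(p,s_j)$ and $\ell_0:=0$. We construct affine solutions $\ell_j$ such that, with $E_j:=E(\ell_j,p,s_j)$,
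\begin{equation}\label{E:ind}
\Delta_j\leq2C_1\Delta(p,s_j/2),\quad E_j\leq\theta^{j/2}E_0,\quad|D\ell_j|\leq2C_1\sum_{l<j}E_l,\quad\alpha(p,s_j)\leq\alpha_0.
\end{equation}
For $j=0$ this holds by Lemma \ref{lem:doubling} and Proposition \ref{prop:neck}(a), which also shows that $E_0\to0$ as $\eps\to0$.

Assume \eqref{E:ind} for $j$. Combine its first inequality with Corollary \ref{cor:est}(iii), and separately with Corollary \ref{cor:est}(i) for $(t,t')=(\theta,\frac12)$. Absorbing the terms $2C_1\kappa\Delta_j$, we get
\begin{equation}\label{E:two}
\Delta_j\leq4C_1^2E_j^2,\qquad\Delta_j\leq4C_1^2\Delta_{j+1}.
\end{equation}
By the first of these, Corollary \ref{cor:est}(ii) with $p'=p$ gives $\ell_{j+1}$ with
$$E_{j+1}\leq(C_1\theta+2C_1\kappa)E_j\leq\theta^{1/2}E_j,\qquad|D\ell_{j+1}-D\ell_j|\leq2C_1E_j.$$
Also $\Delta_{j+1}\leq\theta^{-n}\Delta_j\leq4C_1^2\theta^{-n}E_0^2$. So $\alpha(p,s_{j+1})\leq\alpha_0$ by \eqref{E:interp}, if $E_0$ is small independently of $j$. Finally, Corollary \ref{cor:est}(i) with $(t,t')=(\theta/2,\theta)$ and the second inequality in \eqref{E:two} give
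$$\Delta_{j+1}\leq C_1\Delta(p,s_{j+1}/2)+4C_1^2\kappa\Delta_{j+1}.$$
This proves \eqref{E:ind} for $j+1$.

It follows from \eqref{E:two} and $4C_1^2\theta\leq\frac14$ that
$$\Delta_0\leq(4C_1^2)^j\Delta_j\leq4C_1^2(4C_1^2\theta)^jE_0^2\longrightarrow0.$$
Thus $\delta=0$ on $B^m_\theta(p)$. By Lemma \ref{lem:doubling}, if $p'\in B_{60}^m$ and $\delta$ vanishes on $B^m_{\theta/2}(p')$, then it vanishes on $B^m_\theta(p')$. Hence $\delta\equiv0$ on $B_{60}^m$.

Therefore $V=M_v$ in $\Psi(\CT)\cap\{|y|<60\}$, and by Lemma \ref{lem:eq} the function $v$ is a solution on $[0,\frac12)\times B_{60}^m$. By Lemma \ref{lem:reg} it is smooth up to $\{r=0\}$, and tends to $0$ in $C^2_{\rm loc}$ as $\eps\to0$. The sheets meet only along $\Psi(\{x=0\})$, because $\Psi$ is injective. The sheets and their common boundary are real-analytic by Krummel's theorem \cite{krummel}, which applies to any stationary sum of $C^{1,\alpha}$ submanifolds with a common boundary that are not all tangent to one plane.
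\end{proof}

\section{Rigid Cones and Proofs of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:rigid}

\subsection{Criteria for Rigidity}

By (P1), a splitting $N$ is a finite union of segments, rays and lines with integer multiplicities. A \emph{vertex} of $N$ is a point of its support near which $N$ is not a line of constant multiplicity. The \emph{degree} of a vertex is twice the density there, and so is at least $3$. By the monotonicity formula each degree is less than $Q$, as otherwise $N$ would be a translate of $\BC_0$. At a vertex of degree $3$, three multiplicity one edges meet at $120^\circ$.

Let $\mathfrak C_Q\subset(S^k)^Q$ be the set of $Q$-tuples of distinct unit vectors with sum zero. As $\iota$ is injective, it is a manifold, with tangent space $\{\dot\w_i\perp\w_i,\ \sum_i\dot\w_i=0\}$.

\begin{prop}\label{prop:rigid}
\begin{enumerate}
\item[(a)] Let $Q\in\{4,5\}$. If $Q=4$ and $k\geq2$, assume that $\BC$ is not a pair of planes. Then every splitting of $\BC$ has a vertex of degree $3$. Consequently $\BC$ is rigid for the class of varifolds without triple junction singularities.
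\item[(b)] Let $\BC$ be as in \textnormal{(a)}, with $k=1$ if $Q=5$. If no two of the $\w_i$ make an angle of $120^\circ$, then $\BC$ is rigid.
\item[(c)] Let $Q\geq4$ be even and $e\in S^k$. Almost every element of the non-empty open subset of $\mathfrak C_Q$ on which each $\w_i$ is within $1/(10Q)$ of $\pm e$ defines a rigid cone.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The sum of the degrees has the parity of $Q$. So if $Q=5$, some degree is $3$. If $Q=4$ and no degree is $3$, then $N$ has no vertex. It then consists of two disjoint non-parallel lines, which is the excluded case. The last assertion follows from (P2).

(b) Let $N$ be a splitting, and suppose first that $k=1$. Then each vertex of degree $4$ is a crossing of two lines. Fix a vertex of degree $3$, and keep only those edges of $N$ which are parallel to one of its three edges. The result is stationary and has a point of density $3/2$, so it has at least three ends. Among any three of the six possible directions, two make an angle of $120^\circ$.

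Now let $Q=4$ with $k$ arbitrary, so that all vertices have degree $3$. We must show that some vertex carries two unbounded edges. Suppose not. By stationarity each extreme point of the convex hull of the vertices carries one unbounded edge, so there are at most four extreme points. The other two edges at an extreme point lie in the hull and make an obtuse angle. Hence each extreme point is the obtuse vertex of some triangle of extreme points. So there are four extreme points $A_1,\dotsc,A_4$, and the four triangles are obtuse at different points. Let $A_1A_2$ be a longest side. Then $A_1A_2A_3$ and $A_1A_2A_4$ are obtuse at $A_3$ and $A_4$, and the other two triangles at $A_1$ and $A_2$. So the closed quadrilateral $A_1A_3A_2A_4$ has four obtuse angles. This is impossible, as its angles sum to at most $2\pi$.

(c) Fix a finite weighted graph with $Q$ labelled ends, allowing nodes of degree $2$ so that each end starts at a node. Consider the pairs $(\w,\mathbf a)$, where $\w\in\mathfrak C_Q$ and $\mathbf a$ is a placement of the nodes, with adjacent nodes distinct, for which the network with ends in the directions $\w_i$ is stationary. They form a semi-algebraic set, and hence a finite union of manifolds. Let $\lambda(\mathbf a)$ be the weighted length of the bounded edges, and let $a_i$ be the initial point of the $i^{\rm th}$ end. Stationarity says that $d\lambda=\sum_i\w_i\cdot da_i$ at $\mathbf a$, and so $\lambda=\sum_i\w_i\cdot a_i$ by homogeneity. Hence $\sum_ia_i\cdot d\w_i=0$ on each of the manifolds.

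There are countably many graphs. By Sard's theorem, almost every $\w$ is a regular value of all the projections to $\mathfrak C_Q$. For such an $\w$ and any splitting $N$, the tuple $(a_i)$ is normal to $\mathfrak C_Q$. That is, the lines containing the ends of $N$ pass through a common point $x_0$.

Suppose also that each $\w_i$ is within $1/(10Q)$ of $\pm e$, and let $e'\perp e$ be a unit vector. Take a hyperplane normal to $e'$ which contains no vertex or edge. By stationarity, the sum of $|\tau\cdot e'|$ over the directions $\tau$ of the edges crossing it, with multiplicity, equals $\sum_i(\w_i\cdot e')_+\leq\frac1{10}$. So all edges make an angle of at most $\arcsin\frac1{10}$ with $\pm e$, and $|\tau\cdot\tau'|>\frac12$ for any two edge directions.

As $N$ is not a cone with vertex $x_0$, it has a vertex $x_1\neq x_0$. Take $x_1$ as far from $x_0$ as possible, and put $\tau_0:=(x_1-x_0)/|x_1-x_0|$. Every edge leaving $x_1$ has $\tau\cdot\tau_0<0$, and hence $\tau\cdot\tau_0<-\frac12$, except for at most one multiplicity one end with direction $\tau_0$. Balancing in the direction $\tau_0$ shows that $x_1$ has degree at most $2$, a contradiction.
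\end{proof}

\subsection{Proofs of Theorems \ref{thm:B} and \ref{thm:C}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:rigid}(a) and (b), Theorem \ref{thm:main} applies to a suitable rescaling of $V$ about $X$. So $X$ is a classical singularity. If $Q=4$, the four conormals at each point of the common boundary lie in a $2$-plane and sum to zero, so they are opposite in pairs. Opposite sheets therefore join to form stationary $C^1$ hypersurfaces, and these are real-analytic.

For the converse let $\w_1\cdot\w_2=-\frac12$. Then $e:=\w_1+\w_2$ and $e':=(\w_1-\w_2)/\sqrt3$ are orthonormal, and $e+\sum_{i\geq3}\w_i=0$. By the Cauchy--Kovalevskaya theorem, there is a solution $h(t,y)$ of the minimal surface equation near $0\in\R\times\R^m$ with $h=0$, $|Dh|=\sqrt3$ and $\del_th>0$ on $\{t=|y|^2\}$. Let $V$ be the sum of $H_3,\dotsc,H_Q$, the flat region $\{(te,y):0\leq t\leq|y|^2\}$, and the two sheets $\{(te\pm h(t,y)e',y):t\geq|y|^2\}$.

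The conormals cancel along $\{x=0\}$ and along $\{x=|y|^2e\}$. So $V$ is stationary near $0$, and its tangent cone there is $\BC$. Near a classical singularity with this tangent cone, the density takes only the values $1$ and $Q/2$ on the support. But $\Theta_V(0,y)=(Q-1)/2$ for small $y\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\mathcal S$ be the set of points, in the region considered, at which every tangent cone has a spine of dimension at most $n-3$. It satisfies (iv) by stratification. At any other point, some tangent cone is the product of $\R^{n-2}$ with a cone in $\R^3$, whose link is a geodesic net by (P1). The density bound shows that the vertices of this net have degree at most $5$, or at most $4$ in the second case of the theorem. Odd degrees are excluded by (P3) and (P2) respectively. So every vertex is a crossing of two arcs, and the net is a sum of at most two great circles.

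The tangent cone is thus a multiplicity one hyperplane, a multiplicity two hyperplane, or a pair of distinct hyperplanes. In the first two cases the point lies in $\Omega\cup\mathcal B$. In the third we apply Theorem \ref{thm:B}, noting that a cycle mod $2$ has no triple junction singularities.
\end{proof}

\section{Concluding Remarks and Future Questions}

The proof of Proposition \ref{prop:rigid}(c) shows that, for almost every element of $\mathfrak C_Q$, the ends of any splitting lie on concurrent lines. We have excluded such splittings only on an open subset of $\mathfrak C_Q$.

\begin{enumerate}
\item[(Q1)] Is almost every simple classical cone rigid, for all $Q$ and $k$?
\end{enumerate}

When the cone is not rigid, Theorem \ref{thm:B} shows that non-classical points can occur. Replacing $|y|^2$ by $y_1^2$ in the example gives an $(n-2)$-dimensional set of them.

\begin{enumerate}
\item[(Q2)] For a stationary integral varifold in Euclidean space, does the set of non-classical points with a simple classical tangent cone always have dimension at most $n-2$?
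\end{enumerate}

Finally, our comparison surface $M_u$ comes from a uniformly convex problem and is smooth up to its spine. Neither property is available for the multi-valued sheets of \cite{minter}.

\begin{enumerate}
\item[(Q3)] Can density gaps accumulate at a point whose tangent cone is a classical cone with multiplicities, if the cross-section of that cone admits no splitting?
\end{enumerate}

\end{document}
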